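\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage{enumerate}

\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Gauduchon conjecture on almost complex manifolds]{The Gauduchon conjecture on compact almost complex manifolds}
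\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth positive volume form on a compact almost complex manifold of real dimension at least four is the volume form of a Gauduchon metric. This settles the Gauduchon conjecture for non-integrable almost complex structures. We also determine which Gauduchon metrics are weak limits of solutions.
\end{abstract}
\maketitle

\section{Introduction}\label{introduction}

Throughout, $(M,J)$ is a compact connected almost complex manifold without boundary, of real dimension $2n\geq4$, and $\chi$ is a fixed almost Hermitian metric. We identify almost Hermitian metrics with smooth positive real $(1,1)$-forms. Such a metric $\omega$ is called \emph{Gauduchon} if $\de\dbar\omega^{n-1}=0$, or equivalently if its Lee form is coclosed. Given a smooth positive volume form $\sigma$, we study the system
\begin{equation}\label{system}
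\omega^{n}=\sigma, \qquad \de\dbar\omega^{n-1}=0, \qquad \omega>0.
\end{equation}

Gauduchon \cite{Gauduchon77} proved that every almost Hermitian metric on $(M,J)$ is conformal to a Gauduchon metric. His theorem does not need $J$ to be integrable (see also \cite[Section 2]{CTW19}). In 1984 he conjectured that \eqref{system} is solvable on every compact complex manifold \cite[IV.5]{Gauduchon84}. On K\"ahler manifolds this follows from Yau's solution \cite{Yau78} of the Calabi conjecture.

When $J$ is integrable and $n=2$, the conjecture follows from Cherrier's work \cite{Cherrier87} on the complex Monge--Amp\`ere equation. In higher dimensions, Popovici \cite{Popovici15} and Tosatti-Weinkove \cite{TW19} reduced it to a scalar equation, related to the form-type equation of Fu-Wang-Wu \cite{FWW10}. They start from a Gauduchon metric $\omega_{0}$ and use the ansatz
\begin{equation}\label{ansatz}
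\omega^{n-1}=\omega_{0}^{n-1}+\ddbar u\wedge\chi^{n-2}
+\mathrm{Re}\big(\sqrt{-1}\de u\wedge\dbar\chi^{n-2}\big).
\end{equation}
Sz\'ekelyhidi-Tosatti-Weinkove \cite{STW17} solved this equation and thereby proved the conjecture for all compact complex manifolds. Related second order estimates are due to Guan-Nie \cite{GN21}.

When $J$ is not integrable, the scalar equations can still be solved. Chu-Tosatti-Weinkove \cite{CTW19} treated the Monge--Amp\`ere equation, and Huang-Zhang \cite{HZ21} treated the equation of \cite{STW17}. These theorems do not give solutions of \eqref{system}. The ansatz \eqref{ansatz} preserves the Gauduchon condition because $\de^{2}=\dbar^{2}=0$, and these identities are equivalent to integrability. As far as we know, the solvability of \eqref{system} for a general almost complex structure has been open in every dimension. If $n=2$ and the second equation is strengthened to $d\omega=0$, one obtains the equation of Donaldson \cite{Donaldson06} (see also \cite{TWY08}), which we do not treat.

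We solve \eqref{system} by means of the following existence theorem, in which $\omega_{0}$ plays the role of a strict subsolution.

\begin{theorem}\label{main theorem}
Let $\omega_{0}$ be an almost Hermitian metric on $(M,J)$, and let $\sigma$ be a smooth positive volume form with $\sigma<\omega_{0}^{n}$ everywhere. Let $V$ be a finite dimensional space of smooth real $(1,1)$-forms. Then there is an almost Hermitian metric $\omega$ on $(M,J)$ such that
\begin{equation}\label{main equation}
\begin{cases}
\ \omega^{n}=\sigma, \\[1mm]
\ \de\dbar\omega^{n-1}=\de\dbar\omega_{0}^{n-1}, \\[1mm]
\ \int_{M}\gamma\wedge\omega^{n-1}=\int_{M}\gamma\wedge\omega_{0}^{n-1} \quad \text{for all $\gamma\in V$}.
\end{cases}
\end{equation}
It satisfies $C^{-1}\omega_{0}\leq\omega\leq C\omega_{0}$, where $C$ depends only on $M$ and on an upper bound for $\omega_{0}^{n}/\sigma$.
\end{theorem}

The first consequence is the Gauduchon conjecture for arbitrary $J$. We write $\mathrm{Ric}(\omega)$ for the Chern-Ricci form of the canonical connection of $\omega$, normalized to represent $2\pi c_{1}(M,J)$.

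\begin{theorem}\label{Gauduchon conjecture}
Let $(M,J)$ be a compact almost complex manifold of real dimension $2n\geq4$. For every smooth positive volume form $\sigma$, there is a Gauduchon metric $\omega$ with $\omega^{n}=\sigma$. Consequently, for every $F\in C^{\infty}(M,\mathbb{R})$ there is a Gauduchon metric $\omega$ with
\[
\mathrm{Ric}(\omega)=\mathrm{Ric}(\chi)-\frac{1}{2}dJdF.
\]
\end{theorem}

The second consequence describes how large the set of solutions is.

\begin{theorem}\label{weak closure}
Let $\sigma$ be a smooth positive volume form and $\omega_{0}$ a Gauduchon metric on $(M,J)$. The following are equivalent.
\begin{enumerate}\setlength{\itemsep}{1mm}
\item $\omega_{0}^{n}\geq\sigma$ everywhere.
\item There are solutions $\omega_{j}$ of \eqref{system}, uniformly equivalent to $\chi$, such that $\omega_{j}^{n-1}\to\omega_{0}^{n-1}$ as currents.
\end{enumerate}
\end{theorem}

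Let us explain the proof of Theorem \ref{main theorem}. One might try to correct \eqref{ansatz} by terms involving the Nijenhuis tensor and then use the continuity method. There is an obstruction to this. On the nearly K\"ahler sphere $S^{6}$, the linearization of \eqref{system} at the round metric is not surjective, so the solutions cannot depend smoothly on $\sigma$ there (Proposition \ref{six sphere}).

Instead, we lower the volume form of $\omega_{0}$ in finitely many steps. In each step we add to $\omega^{n-1}$ an off-diagonal term which rotates with a large frequency $\lambda$. This lowers the determinant by a prescribed factor and preserves $\de\dbar\omega^{n-1}$ to leading order. An expansion in $\lambda^{-1}$ makes the error smaller than any given power of $\lambda^{-1}$. The main point is to remove the remaining error in spite of the obstruction above. We let the rotation take place on an open set of full measure. We then prove that the linearized operator at the oscillating metric is coercive, uniformly in $\lambda$, even if the one at the original metric has a kernel (Theorem \ref{linear estimate}). A contraction argument gives an exact smooth solution.

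The rotating perturbations go back to Nash \cite{Nash54}, and the passage from strict subsolutions to solutions is the usual viewpoint of convex integration (see e.g. \cite{DS09}). We solve underdetermined linear equations by composing with the adjoint, as in \cite{Corvino00}. Lemmas \ref{Garding} and \ref{coercivity} use ideas from compensated compactness \cite{Tartar79}. For the scalar curvature equation, high frequency constructions were recently given in \cite{Wan26,Flex26}. In particular, \cite{Flex26} combines an ansatz of arbitrary precision with the observation that oscillations destroy the kernel of the adjoint linearized operator. Our argument has the same general form, with a different ansatz and a different coercivity estimate.

Here is the plan of the paper. Section \ref{preliminaries} rewrites \eqref{main equation} and discusses its linearization. Approximate solutions are constructed in Section \ref{approximate solutions}, and the linearized operator is inverted in Section \ref{uniform linear estimate}. Theorem \ref{main theorem} is proved in Section \ref{proof of main theorem}, and Theorems \ref{Gauduchon conjecture} and \ref{weak closure} are deduced from it in Section \ref{applications}.

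\section{Preliminaries}\label{preliminaries}

\subsection{Notations}
The operators $\de$ and $\dbar$ are the components of $d$ of bidegree $(1,0)$ and $(0,1)$. On $1$-forms we set $(J\alpha)(X)=-\alpha(JX)$. For a real function $u$, put
\[
Du=\ddbar u=\frac{1}{2}(dJdu)^{(1,1)}.
\]
Let $\{e_{i}\}$ be a local $(1,0)$-frame with dual coframe $\{\theta^{i}\}$. We write real $(1,1)$-forms as $\beta=\sqrt{-1}\beta_{i\ov{j}}\theta^{i}\wedge\ov{\theta}^{j}$. Then
\begin{equation}\label{local formula}
(Du)_{i\ov{j}}=e_{i}\ov{e}_{j}u-[e_{i},\ov{e}_{j}]^{(0,1)}u.
\end{equation}
Up to sign, the principal symbol of $D$ at a real covector $\xi\neq0$ is the rank one form $\beta_{\xi}=\sqrt{-1}\xi^{(1,0)}\wedge\xi^{(0,1)}$. The operator $\mathrm{tr}_{\chi}D$ is elliptic and has no zero order term. Functions are always integrated against $\chi^{n}$, and $H^{k}$ denotes the $L^{2}$ Sobolev space.

Let $\cH$ be the real vector bundle of Hermitian tensors $A=A^{i\ov{j}}e_{i}\otimes\ov{e}_{j}$. It is dual to the bundle of real $(1,1)$-forms through $\la A,\beta\ra=A^{i\ov{j}}\beta_{i\ov{j}}$. We compute $\det A$ in a $\chi$-unitary frame. If $A>0$, then $A^{-1}$ is the positive $(1,1)$-form with $A^{i\ov{j}}(A^{-1})_{k\ov{j}}=\delta^{i}_{k}$, and the derivative of $\log\det$ at $A$ is $B\mapsto\la B,A^{-1}\ra$.

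To a metric $\omega$ we attach the positive section $A_{\omega}=(\omega^{n}/\chi^{n})\,\omega^{-1}$ of $\cH$. It satisfies
\begin{equation}\label{dictionary}
\la A_{\omega},\beta\ra\chi^{n}=n\beta\wedge\omega^{n-1}, \qquad
\det A_{\omega}=\Big(\frac{\omega^{n}}{\chi^{n}}\Big)^{n-1}.
\end{equation}
Every smooth positive section $A$ arises in this way, from $\omega=(\det A)^{\frac{1}{n-1}}A^{-1}$.

Let $P$ be the formal adjoint of $D$, so that $\int_{M}u\,PA=\int_{M}\la A,Du\ra$. The function $PA$ has mean zero. We have $d=\de+\dbar$ on $(2n-1)$-forms and $\de\dbar u=-\dbar\de u$ on functions. Hence Stokes' theorem gives
\begin{equation}\label{P formula}
(PA_{\omega})\chi^{n}=n\ddbar\omega^{n-1}.
\end{equation}

If $\gamma=Du$, the third line of \eqref{main equation} follows from the second. So we may replace $V$ by a complement of $V\cap D(C^{\infty}(M))$ in $V$, and we assume from now on that
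\begin{equation}\label{V assumption}
V\cap D(C^{\infty}(M))=\{0\}.
\end{equation}
Define
\[
\cX^{k}=\Big\{z=(v,\gamma)\in H^{k}(M)\oplus V:\int_{M}v=0\Big\}, \qquad
\|z\|_{k}=\|v\|_{H^{k}}+\|\gamma\|_{L^{2}},
\]
and denote the $L^{2}$ inner product on $\cX^{0}$ by $(\cdot,\cdot)$. For a section $A$ of $\cH$, let $\Pi A\in V$ be determined by $(\Pi A,\gamma)=\int_{M}\la A,\gamma\ra$ for all $\gamma\in V$. Set
\[
\cD z=Dv+\gamma, \qquad \cP A=(PA,\Pi A),
\]
so that $(\cP A,z)=\int_{M}\la A,\cD z\ra$. By \eqref{dictionary} and \eqref{P formula}, the system \eqref{main equation} is equivalent to
\begin{equation}\label{reformulation}
A>0, \qquad \det A=\Big(\frac{\sigma}{\chi^{n}}\Big)^{n-1}, \qquad \cP A=\cP A_{\omega_{0}}.
\end{equation}
We will use the fact that
\begin{equation}\label{injectivity}
\text{$\cD$ is injective on $\cX^{2}$}.
\end{equation}
Indeed, if $Dv+\gamma=0$, then taking the trace shows that $v$ is smooth. Thus $\gamma=0$ by \eqref{V assumption}. The strong maximum principle shows that $v$ is constant, hence zero.

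\subsection{The linearized problem}
For a smooth positive section $W$ of $\cH$, define a bundle map $T_{W}$ from real $(1,1)$-forms to $\cH$ by
\[
(T_{W}\beta)^{i\ov{j}}=W^{i\ov{l}}W^{k\ov{j}}\beta_{k\ov{l}}-\frac{1}{n}\la W,\beta\ra W^{i\ov{j}}.
\]
In a frame where $W$ is the identity matrix, one sees that $\la T_{W}\beta,\beta'\ra$ is symmetric in $\beta,\beta'$ and that
\begin{equation}\label{T properties}
\la T_{W}\beta,W^{-1}\ra=0, \qquad
\la T_{W}\beta,\beta\ra=\Big|\beta-\frac{1}{n}\la W,\beta\ra W^{-1}\Big|^{2}_{W^{-1}}.
\end{equation}
The first identity says that $T_{W}\beta$ is tangent at $W$ to the level set of $\det$. Since $\beta_{\xi}$ has rank one and $n\geq2$, we also have
\begin{equation}\label{symbol}
\la T_{W}\beta_{\xi},\beta_{\xi}\ra=\Big(1-\frac{1}{n}\Big)\la W,\beta_{\xi}\ra^{2}>0 \quad \text{for $\xi\neq0$}.
\end{equation}

Let $S$ be any smooth symmetric bundle map with $\la S\beta_{\xi},\beta_{\xi}\ra>0$ for $\xi\neq0$. Then $PSD$ is a formally self-adjoint scalar elliptic operator of order four, which kills constants and takes values in the functions of mean zero. Since $V$ is a finite dimensional space of smooth forms, it follows that
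\begin{equation}\label{Fredholm}
\cP S\cD:\cX^{k+4}\to\cX^{k} \ \text{is Fredholm of index zero},
\end{equation}
and that $z$ is smooth whenever $\cP S\cD z$ is smooth.

The next lemma solves the linearization of \eqref{reformulation} up to a multiple of a given weight.

\begin{lemma}\label{weighted lemma}
Let $G$ be a smooth positive $(1,1)$-form, and let $\rho$ be a smooth real function which is nonzero on a dense set. For every $h\in C^{\infty}(M)$, there are a smooth section $B$ of $\cH$ and a function $w\in C^{\infty}(M)$ such that
\[
\cP B=0, \qquad \la B,G\ra=h+\rho^{2}w.
\]
\end{lemma}

\begin{proof}
Put $W=G^{-1}$ and $S\beta=T_{W}\beta+\rho^{2}\la W,\beta\ra W$. Suppose that $\cP S\cD z=0$. Then $\beta=\cD z$ is smooth and $\int_{M}\la S\beta,\beta\ra=0$. By \eqref{T properties}, the trace free part of $\beta$ with respect to $G$ vanishes, and its trace vanishes on a dense set. So $\beta=0$, and $z=0$ by \eqref{injectivity}. Now \eqref{Fredholm} provides a smooth $z$ with $\cP S\cD z=-\cP(\frac{h}{n}W)$. Take $B=\frac{h}{n}W+S\cD z$ and $w=n\la W,\cD z\ra$.
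\end{proof}

The term $\rho^{2}w$ cannot be dropped. The following example is not needed in the proofs, but it explains their design.

\begin{proposition}\label{six sphere}
Let $(\chi,J)$ be the standard nearly K\"ahler structure on the unit sphere $S^{6}\subset\mathbb{R}^{7}$, and let $v$ be the restriction of a nonzero linear function. There is no smooth family of Gauduchon metrics $\omega_{s}$ on $(S^{6},J)$ which equals $\chi$ at $s=0$ and satisfies $\omega_{s}^{3}=e^{sv+c(s)}\chi^{3}$ with constants $c(s)$.
\end{proposition}

\begin{proof}
Let $g$ be the round metric and $\nabla$ its Levi-Civita connection. The nearly K\"ahler identity $(\nabla_{X}J)X=0$ implies $(\nabla_{X}J)JX=(\nabla_{JX}J)X=0$. Since $\nabla^{2}v=-vg$, we get
\[
(dJdv)(X,JX)=\nabla^{2}v(X,X)+\nabla^{2}v(JX,JX)=-2v|X|^{2},
\]
that is, $Dv=-v\chi$. Hence every Gauduchon metric $\omega$ satisfies $\int_{S^{6}}v\,\chi\wedge\omega^{2}=0$. Differentiating this along $\omega_{s}$ at $s=0$ gives $\int_{S^{6}}v\,\chi^{2}\wedge\dot{\omega}=0$. The volume condition gives $3\chi^{2}\wedge\dot{\omega}=(v+\dot{c})\chi^{3}$. As $v$ has mean zero, we obtain $\int_{S^{6}}v^{2}=0$, which is absurd.
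\end{proof}

\subsection{Oscillating sections}
A real function on $M$ has critical points, so it cannot be the phase of a wave on all of $M$. We use phases which are only piecewise smooth, together with amplitudes that vanish to infinite order where the pieces meet.

\begin{defn}
An open set $U\subset M$ is \emph{admissible} if $M\setminus U$ has measure zero and $U$ is a finite disjoint union of open sets $U_{a}$, each relatively compact in a coordinate ball $O_{a}$.
\end{defn}

Fix such a set. A tensor on $U$ is \emph{piecewise smooth} if on each $U_{a}$ it is the restriction of a smooth tensor on $O_{a}$. The \emph{phase} $\phi$ is the piecewise smooth function which equals the first coordinate of $O_{a}$ on $U_{a}$.

Let $t\in S^{1}=\mathbb{R}/2\pi\mathbb{Z}$. A smooth tensor $Y(x,t)$ on $M$, depending smoothly on $t$, is \emph{flat} if it vanishes together with all its derivatives when $x\notin U$. Every derivative of a flat tensor is $O(\mathrm{dist}(x,M\setminus U)^{k})$ for all $k$. So the product of a flat tensor and a piecewise smooth tensor, extended by zero, is smooth and flat.

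We write $[Y]$ for the average of $Y$ in $t$. We call a smooth $Y(x,t)$ a \emph{profile} if $\de_{t}Y$ is flat, or equivalently if $Y-[Y]$ is flat. Derivatives of profiles and smooth functions of profiles are again profiles. For a profile $Y$ and $\lambda\geq1$, define
\[
Y^{\lambda}(x)=Y(x,\lambda\phi(x)) \ \ \text{for $x\in U$}, \qquad
Y^{\lambda}(x)=[Y](x) \ \ \text{for $x\notin U$}.
\]
By flatness $Y^{\lambda}$ is smooth on $M$, and the chain rule gives
\begin{equation}\label{profile bound}
\|Y^{\lambda}\|_{C^{k}(M)}\leq C_{k}\lambda^{k}\|Y\|_{C^{k}(M\times S^{1})}.
\end{equation}
For a scalar profile we have
\begin{equation}\label{averaging}
\int_{M}Y^{\lambda}=\int_{M}[Y]+O(\lambda^{-k}) \quad \text{for every $k$}.
\end{equation}
To see this, write $Y-[Y]=\de_{t}Z$ with $Z$ flat and $[Z]=0$. Let $X$ be the first coordinate vector field on each $U_{a}$, so that $X\phi=1$. The divergence theorem for the smooth vector field $Z^{\lambda}X$ gives
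\[
\int_{M}(\de_{t}Z)^{\lambda}=-\lambda^{-1}\int_{M}(XZ+Z\,\mathrm{div}X)^{\lambda}.
\]
The profile on the right is again flat with average zero, so we can iterate.

\section{Approximate solutions}\label{approximate solutions}

In this section and the next one, we fix a smooth positive section $A$ of $\cH$, an admissible open set $U$, and a flat function $\rho\in C^{\infty}(M)$ with
\begin{equation}\label{rho assumption}
0<\rho<1 \quad \text{on $U$}.
\end{equation}
Note that $\max_{M}\rho<1$. Constants may depend on these data, on $(M,J,\chi)$, on $V$, and on the integer $N$ below. They never depend on $\lambda$.

\begin{proposition}\label{approximate solution}
Let $N\geq2$. For all large $\lambda$, there is a smooth positive section $W=W_{N,\lambda}$ of $\cH$ such that, for every $k\geq0$,
\begin{enumerate}\setlength{\itemsep}{1mm}
\item $\det W=(1-\rho^{2})\det A$,
\item $\|W\|_{C^{k}}\leq C_{k}\lambda^{k}$ and $\|W-W_{0}^{\lambda}\|_{C^{0}}\leq C\lambda^{-1}$, with $W_{0}$ as in \eqref{W0},
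\item $\|\cP W-\cP A\|_{k}\leq C_{k}\lambda^{k+1-N}$.
\end{enumerate}
\end{proposition}

\subsection{The leading term}
The section $A$ is a Hermitian metric on $(1,0)$-forms, and $\de\phi$ has no zeros on the ball $O_{a}$. So on $O_{a}$ we can choose an $A$-unitary coframe whose first element is proportional to $\de\phi$. The dual frame $\{e_{i}\}$ is piecewise smooth on $U$ and satisfies
\begin{equation}\label{frame}
A=\sum_{i}E_{i}, \qquad e_{i}\phi=\ov{e}_{i}\phi=0 \ \ \text{for $i\geq2$},
\end{equation}
where $E_{i}=e_{i}\otimes\ov{e}_{i}$. From now on all components refer to this frame. The function $\kappa=|e_{1}\phi|^{2}$ and its reciprocal are piecewise smooth. If $Y$ is a profile with values in $\cH$, the chain rule gives
\begin{equation}\label{two scale}
P(Y^{\lambda})=\big(\lambda^{2}\kappa\,\de_{t}^{2}Y^{1\ov{1}}+\lambda\,Q\de_{t}Y+PY\big)^{\lambda}.
\end{equation}
On the right, $P$ acts in the variable $x$, and $Q$ is a first order operator in $x$ whose coefficients are piecewise smooth and independent of $t$ and $\lambda$.

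Define
\begin{equation}\label{W0}
R=e^{\sqrt{-1}t}e_{1}\otimes\ov{e}_{2}+e^{-\sqrt{-1}t}e_{2}\otimes\ov{e}_{1}, \qquad W_{0}=A+\rho R.
\end{equation}
Then $W_{0}$ is a profile, and its eigenvalues with respect to $A$ are $1+\rho,1-\rho,1,\ldots,1$. In particular $W_{0}>0$, and
\begin{equation}\label{W0 properties}
[W_{0}]=A, \qquad \de_{t}W_{0}^{1\ov{1}}=0, \qquad \det W_{0}=(1-\rho^{2})\det A.
\end{equation}
Put $\tau=(1-\rho^{2})^{-1}$. The form $W_{0}^{-1}$ has components
\begin{equation}\label{W0 inverse}
(W_{0}^{-1})_{1\ov{1}}=(W_{0}^{-1})_{2\ov{2}}=\tau, \qquad
(W_{0}^{-1})_{1\ov{2}}=\ov{(W_{0}^{-1})_{2\ov{1}}}=-\tau\rho\,e^{-\sqrt{-1}t},
\end{equation}
and its remaining components are $\delta_{ij}$. Therefore
\begin{equation}\label{traces}
\la E_{1},W_{0}^{-1}\ra=\la E_{2},W_{0}^{-1}\ra=\tau, \qquad \la R,W_{0}^{-1}\ra=-2\tau\rho.
\end{equation}

\subsection{Higher order terms}
Set $W_{-1}=0$. Suppose that $j\geq1$ and that profiles $W_{0},\ldots,W_{j-1}$ have been chosen. Define
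\[
r_{j}=-Q\de_{t}W_{j-1}-P\big(W_{j-2}-[W_{j-2}]\big).
\]
This function is flat, and $[r_{j}]=0$. Let $-h_{j}$ be the coefficient of $\ve^{j}$ in the Taylor expansion of
\[
\log\det\big(W_{0}+\ve W_{1}+\cdots+\ve^{j-1}W_{j-1}\big)
\]
at $\ve=0$. Then $h_{j}$ is a profile.

\begin{lemma}\label{corrector}
There is a profile $W_{j}$ with values in $\cH$ such that
\begin{equation}\label{corrector equations}
\kappa\,\de_{t}^{2}W_{j}^{1\ov{1}}=r_{j}, \qquad \cP[W_{j}]=0, \qquad \la W_{j},W_{0}^{-1}\ra=h_{j}.
\end{equation}
\end{lemma}

\begin{proof}
The average $G=[W_{0}^{-1}]$ is a smooth positive $(1,1)$-form on $M$, and $\rho$ is nonzero on the dense set $U$. Lemma \ref{weighted lemma} gives smooth $B$ and $w$, independent of $t$, with
\[
\cP B=0, \qquad \la B,G\ra=[h_{j}]+\rho^{2}w.
\]
Since $[r_{j}]=0$, there is a unique function $a$ with $\kappa\,\de_{t}^{2}a=r_{j}$ and $[a]=0$. Put
\[
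b=\tau^{-1}\big(h_{j}-[h_{j}]-\la B,W_{0}^{-1}-G\ra\big).
\]
Both $a$ and $b$ are flat and have average zero. Hence
\[
W_{j}=B+a(E_{1}-E_{2})+bE_{2}+\frac{\rho w}{2\tau}R
\]
is a profile with $[W_{j}]=B$ and $W_{j}^{1\ov{1}}=B^{1\ov{1}}+a$. This gives the first two equations. For the third, \eqref{traces} yields
\[
\la W_{j},W_{0}^{-1}\ra=\la B,W_{0}^{-1}\ra+\tau b-\rho^{2}w
=h_{j}-[h_{j}]+\la B,G\ra-\rho^{2}w=h_{j}. \qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{approximate solution}}
Choose $W_{1},\ldots,W_{N}$ successively by Lemma \ref{corrector}, and put
\[
\widehat{W}=\sum_{j=0}^{N}\lambda^{-j}W_{j}^{\lambda}.
\]
For large $\lambda$ this section is positive, and it satisfies (2) by \eqref{profile bound}.

Expand $P\widehat{W}$ using \eqref{two scale}. The coefficient of $\lambda^{2}$ vanishes by \eqref{W0 properties}. For $1\leq j\leq N$, the coefficient of $\lambda^{2-j}$ is
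\[
\kappa\,\de_{t}^{2}W_{j}^{1\ov{1}}+Q\de_{t}W_{j-1}+PW_{j-2}=P[W_{j-2}].
\]
This equals $PA$ if $j=2$, and it is zero otherwise. Thus
\[
P\widehat{W}-PA=\lambda^{1-N}(Q\de_{t}W_{N}+PW_{N-1})^{\lambda}+\lambda^{-N}(PW_{N})^{\lambda}.
\]
Moreover $[W_{0}]=A$ and $\Pi[W_{j}]=0$ for $j\geq1$, so \eqref{averaging} gives $\Pi\widehat{W}-\Pi A=O(\lambda^{-N})$. By \eqref{profile bound}, $\widehat{W}$ satisfies (3).

For $1\leq j\leq N$, the coefficient of $\ve^{j}$ in $\log\det(\sum_{i=0}^{N}\ve^{i}W_{i})$ is $\la W_{j},W_{0}^{-1}\ra-h_{j}=0$. So for small $\ve>0$,
\[
\log\det\Big(\sum_{i=0}^{N}\ve^{i}W_{i}\Big)=\log\det W_{0}+\ve^{N+1}Y_{\ve},
\]
where the profiles $Y_{\ve}$ are bounded in every $C^{k}(M\times S^{1})$, uniformly in $\ve$. Define
\[
W=\exp\Big(-\frac{1}{n}\lambda^{-N-1}(Y_{1/\lambda})^{\lambda}\Big)\widehat{W}.
\]
Then (1) holds by \eqref{W0 properties}. We have $\|W-\widehat{W}\|_{C^{k}}\leq C_{k}\lambda^{k-N-1}$, and $P$ has order two. Hence $W$ also satisfies (2) and (3). \qed

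\section{Uniform linear estimate}\label{uniform linear estimate}

Fix $N\geq2$, let $W=W_{N,\lambda}$ be given by Proposition \ref{approximate solution}, and put
\[
\cL=\cP\,T_{W}\cD.
\]
The goal of this section is to invert $\cL$ at the cost of a power of $\lambda$ which does not depend on $N$.

\begin{theorem}\label{linear estimate}
For all large $\lambda$ and every $k\geq0$, the operator $\cL:\cX^{k+4}\to\cX^{k}$ is an isomorphism, and
\begin{equation}\label{inverse bound}
\|z\|_{k+4}\leq C_{k}\lambda^{2k+6}\|\cL z\|_{k}.
\end{equation}
\end{theorem}

By Proposition \ref{approximate solution} (2), we have $C^{-1}\chi\leq W^{-1}\leq C\chi$ for large $\lambda$. Given $z=(v,\gamma)\in\cX^{2}$, decompose
\begin{equation}\label{decomposition}
\cD z=fW^{-1}+\zeta, \qquad f=\frac{1}{n}\la W,\cD z\ra.
\end{equation}
By \eqref{T properties},
\begin{equation}\label{energy}
\|\zeta\|_{L^{2}}^{2}\leq C(\cL z,z) \quad \text{for $z\in\cX^{4}$}.
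\end{equation}
So we have to control $z$ by the trace free part $\zeta$ alone.

\subsection{A G{\aa}rding inequality}
The usual proof of G{\aa}rding's inequality freezes the coefficients, which is not uniform in $\lambda$. We use an integral identity instead.

\begin{lemma}\label{Garding}
For all large $\lambda$ and all $z\in\cX^{2}$, we have
\[
\|z\|_{2}\leq C\big(\|\zeta\|_{L^{2}}+\|z\|_{1}\big).
\]
\end{lemma}

\begin{proof}
By density we may assume that $v$ is smooth. Consider the quadratic form $q(\beta)=(\mathrm{tr}_{\chi}\beta)^{2}-|\beta|_{\chi}^{2}$. It is twice the second elementary symmetric function of the eigenvalues of $\beta$ with respect to $\chi$. Integration by parts gives $\int_{M}q(Dv)=\int_{M}v\,Kv$, where $K$ is a differential operator of order at most four which depends only on $(M,J,\chi)$. Its fourth order symbol is $q(\beta_{\xi})$, which vanishes because $\beta_{\xi}$ has rank one. So $K$ has order at most three, and
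\[
\int_{M}q(Dv)\leq C\|v\|_{H^{1}}\|v\|_{H^{2}}.
\]
On the other hand, $q(W^{-1})\geq C^{-1}$ because $n\geq2$. Since $Dv=fW^{-1}+\zeta-\gamma$, we have the pointwise inequality
\[
q(Dv)\geq C^{-1}f^{2}-C|\zeta-\gamma|_{\chi}^{2}.
\]
These two inequalities bound $\|f\|_{L^{2}}$, and therefore
\[
\|Dv\|_{L^{2}}^{2}\leq C\big(\|\zeta\|_{L^{2}}^{2}+\|\gamma\|_{L^{2}}^{2}+\|v\|_{H^{1}}\|v\|_{H^{2}}\big).
\]
The elliptic estimate for the fixed operator $\mathrm{tr}_{\chi}D$ gives $\|v\|_{H^{2}}\leq C(\|Dv\|_{L^{2}}+\|v\|_{L^{2}})$. The lemma now follows from Young's inequality.
\end{proof}

\subsection{Removing the lower order term}
This is the step in which the rotation of $W_{0}$ eliminates obstructions like the one in Proposition \ref{six sphere}.

\begin{lemma}\label{coercivity}
For all large $\lambda$ and all $z\in\cX^{2}$, we have $\|z\|_{2}\leq C\|\zeta\|_{L^{2}}$.
\end{lemma}

\begin{proof}
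Otherwise there are $\lambda_{l}\to\infty$ and $z_{l}=(v_{l},\gamma_{l})$ with $\|z_{l}\|_{2}=1$ and $\|\zeta_{l}\|_{L^{2}}\to0$. After passing to a subsequence, $z_{l}$ converges to some $z$, weakly in $\cX^{2}$ and strongly in $\cX^{1}$. Lemma \ref{Garding} shows that $z\neq0$.

Put $\beta_{l}=\cD z_{l}$. The forms $\beta_{l}$ and the functions $f_{l}$ of \eqref{decomposition} are bounded in $L^{2}$. By Proposition \ref{approximate solution} (2),
\begin{equation}\label{almost conformal}
\beta_{l}-f_{l}\,(W_{0}^{-1})^{\lambda_{l}}\to0 \quad \text{in $L^{2}$}.
\end{equation}
Write $\eta_{l}=e^{\sqrt{-1}\lambda_{l}\phi}$ on $U$. Then \eqref{W0 inverse} and \eqref{almost conformal} give
\begin{equation}\label{two components}
\eta_{l}\,(\beta_{l})_{1\ov{2}}+\tau\rho f_{l}\to0, \qquad
\eta_{l}^{-1}(\beta_{l})_{2\ov{2}}-\tau\eta_{l}^{-1}f_{l}\to0 \quad \text{in $L^{2}(U)$}.
\end{equation}

\begin{claim*}
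For $i=1,2$ and for either sign, $\eta_{l}^{\pm1}(\beta_{l})_{i\ov{2}}\to0$ weakly in $L^{2}(U)$.
\end{claim*}

\begin{proof}[Proof of Claim]
By \eqref{local formula}, we can write $(\beta_{l})_{i\ov{2}}=\ov{e}_{2}(e_{i}v_{l})+y_{l}$, where
\[
y_{l}=[e_{i},\ov{e}_{2}]^{(1,0)}v_{l}+(\gamma_{l})_{i\ov{2}}.
\]
By \eqref{frame} we have $\ov{e}_{2}\eta_{l}=0$, and so
\[
\eta_{l}^{\pm1}(\beta_{l})_{i\ov{2}}=\ov{e}_{2}\big(\eta_{l}^{\pm1}e_{i}v_{l}\big)+\eta_{l}^{\pm1}y_{l}.
\]
The sequences $e_{i}v_{l}$ and $y_{l}$ converge strongly in $L^{2}(U)$. Since $\phi$ is a coordinate function on each $U_{a}$, the Riemann-Lebesgue lemma shows that their products with $\eta_{l}^{\pm1}$ converge weakly to zero. Hence the left hand side tends to zero as a distribution on $U$. It is bounded in $L^{2}(U)$, and the claim follows.
\end{proof}

The Claim and the first limit in \eqref{two components} show that $\tau\rho f_{l}\to0$ weakly. Since $\tau\rho$ is smooth and positive on $U$, and $f_{l}$ is bounded in $L^{2}$, we get $f_{l}\to0$ weakly in $L^{2}(U)$. In the same way, the second limit gives $\eta_{l}^{-1}f_{l}\to0$ weakly. Taking conjugates, $\eta_{l}f_{l}\to0$ weakly.

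By \eqref{W0 inverse}, each component of $f_{l}(W_{0}^{-1})^{\lambda_{l}}$ is a fixed bounded function times one of $f_{l}$, $\eta_{l}f_{l}$, $\eta_{l}^{-1}f_{l}$. Thus \eqref{almost conformal} shows that $\beta_{l}\to0$ weakly in $L^{2}(U)$. As $U$ has full measure, $\cD z=0$ on $M$. Then $z=0$ by \eqref{injectivity}, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{linear estimate}}
Lemma \ref{coercivity} and \eqref{energy} give
\begin{equation}\label{L2 bound}
\|z\|_{2}\leq C\|\cL z\|_{0}.
\end{equation}
So $\cL$ is injective. It is an isomorphism by \eqref{symbol} and \eqref{Fredholm}.

Let $L=PT_{W}D$. In a fixed finite atlas, write $L=\sum_{|\alpha|\leq4}c_{\alpha}\de^{\alpha}$. Proposition \ref{approximate solution} (2) gives
\[
\|c_{\alpha}\|_{C^{j}}\leq C_{j}\lambda^{4-|\alpha|+j},
\]
and \eqref{symbol} shows that the principal symbol of $L$ is at least $C^{-1}|\xi|^{4}$. Rescale a coordinate ball of radius $2/\lambda$ to the ball of radius $2$. Then $\lambda^{-4}L$ becomes a uniformly elliptic operator whose coefficients are bounded in every $C^{j}$, independently of $\lambda$. Apply the interior $H^{k+4}$ estimate, scale back, and sum the squares over a covering of $M$ by balls of radius $1/\lambda$ whose doubles have bounded overlap. We obtain
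\[
\sum_{j=0}^{k+4}\lambda^{-j}\|\nabla^{j}v\|_{L^{2}}
\leq C_{k}\Big(\sum_{j=0}^{k}\lambda^{-4-j}\|\nabla^{j}Lv\|_{L^{2}}+\|v\|_{L^{2}}\Big),
\]
where $\nabla$ is the Levi-Civita connection of $\chi$. In particular,
\[
\|v\|_{H^{k+4}}\leq C_{k}\lambda^{k+4}\big(\|Lv\|_{H^{k}}+\|v\|_{L^{2}}\big).
\]
The first component of $\cL z$ is $Lv+PT_{W}\gamma$. Since $V$ is finite dimensional, $\|PT_{W}\gamma\|_{H^{k}}\leq C_{k}\lambda^{k+2}\|\gamma\|_{L^{2}}$. Together with \eqref{L2 bound}, these inequalities give \eqref{inverse bound}. \qed

\section{Proof of Theorem \ref{main theorem}}\label{proof of main theorem}

We first correct the approximate solution to an exact one. We then repeat the construction finitely many times.

\subsection{Exact solutions}

\begin{proposition}\label{one step}
Let $A$ be a smooth positive section of $\cH$, let $U$ be admissible, and let $\rho\in C^{\infty}(M)$ be flat and satisfy \eqref{rho assumption}. Then there is a smooth section $A'$ of $\cH$ with
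\[
0<A'\leq2A, \qquad \det A'=(1-\rho^{2})\det A, \qquad \cP A'=\cP A.
\]
\end{proposition}

\begin{proof}
Fix $k=n+2$ and $N=6k+17$, and let $W=W_{N,\lambda}$. There is $\delta>0$, independent of $\lambda$, such that
\[
\Psi(\beta)=\Big(\frac{\det W}{\det(W+T_{W}\beta)}\Big)^{\frac{1}{n}}(W+T_{W}\beta)
\]
is defined and uniformly positive for $|\beta|_{\chi}\leq\delta$. Clearly $\det\Psi(\beta)=\det W$. By the first identity in \eqref{T properties},
\[
\Psi(\beta)=W+T_{W}\beta+\cN(\beta),
\]
where $\cN$ vanishes to second order at $\beta=0$.

Regard $\cN$ as a function of $(x,\beta)$. By Proposition \ref{approximate solution} (2), its derivatives of order $j$ in $x$ and of any fixed order in $\beta$ are $O(\lambda^{j})$. Since $k+2>n$, the space $H^{k+2}$ is an algebra contained in $C^{0}$. The standard product and composition estimates, applied to $\lambda^{-k-2}\cN$, give
\begin{equation}\label{quadratic}
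\big\|\cP\cN(\cD z)-\cP\cN(\cD z')\big\|_{k}
\leq C\lambda^{k+2}\big(\|z\|_{k+4}+\|z'\|_{k+4}\big)\|z-z'\|_{k+4}
\end{equation}
for $z,z'$ in a ball about $0\in\cX^{k+4}$ whose radius does not depend on $\lambda$.

The equation $\cP\Psi(\cD z)=\cP A$ says that $z$ is a fixed point of
\[
\Theta(z)=\cL^{-1}\big(\cP A-\cP W-\cP\cN(\cD z)\big).
\]
Consider $\Theta$ on the closed ball of radius $r=\lambda^{-3k-9}$ in $\cX^{k+4}$. By Theorem \ref{linear estimate} and \eqref{quadratic}, its Lipschitz constant there is at most
\[
C\lambda^{2k+6}\lambda^{k+2}r=C\lambda^{-1}.
\]
By Theorem \ref{linear estimate} and Proposition \ref{approximate solution} (3),
\[
\|\Theta(0)\|_{k+4}\leq C\lambda^{2k+6}\lambda^{k+1-N}=C\lambda^{-1}r.
\]
So for large $\lambda$, the map $\Theta$ is a contraction of this ball into itself. Let $z=(v,\gamma)$ be its fixed point, and put $A'=\Psi(\cD z)$. Then $A'>0$, $\cP A'=\cP A$ and $\det A'=(1-\rho^{2})\det A$. Moreover $A'=W_{0}^{\lambda}+O(\lambda^{-1})$ uniformly, and $W_{0}^{\lambda}\leq(1+\max_{M}\rho)A$. Hence $A'\leq2A$ for large $\lambda$.

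It remains to check smoothness. The Sobolev embedding gives $v\in C^{5,\alpha}(M)$ for $\alpha\in(0,1)$. This function solves
\[
P\Psi(Dv+\gamma)=PA,
\]
a quasilinear scalar equation of order four. Its coefficients are smooth functions of $x$ and of the derivatives of $v$ up to order three. Its principal symbol at $v$ is
\[
\la\Psi'(\cD z)\beta_{\xi},\beta_{\xi}\ra=\la T_{W}\beta_{\xi},\beta_{\xi}\ra+O(r)|\xi|^{4},
\]
which is positive for large $\lambda$ by \eqref{symbol}. Fix such a $\lambda$. Repeated use of the Schauder regularity theorem gives $v\in C^{\infty}(M)$, so $A'$ is smooth.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem \ref{main theorem}]
Cover $M$ by open coordinate balls $O_{1}',\ldots,O_{m}'$, each relatively compact in a larger concentric coordinate ball. For each $p\in\{1,\ldots,m\}$, list these balls in an order that starts with $O_{p}'$. Remove from each ball the closures of the balls that precede it, and let $U^{(p)}$ be the union of the resulting disjoint open sets. The complement of $U^{(p)}$ lies in the null set $\bigcup_{a}\de O_{a}'$, so $U^{(p)}$ is admissible. Since $O_{p}'\subset U^{(p)}$, the sets $U^{(1)},\ldots,U^{(m)}$ cover $M$.

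Choose smooth functions $\psi_{p}$ which are positive on $U^{(p)}$ and vanish to infinite order on $M\setminus U^{(p)}$. After dividing them by $(\sum_{p}\psi_{p}^{2})^{1/2}$, we have $\sum_{p}\psi_{p}^{2}=1$. Set
\[
h=(n-1)\log\frac{\omega_{0}^{n}}{\sigma}>0, \qquad
\rho_{p}=\big(1-e^{-h\psi_{p}^{2}}\big)^{\frac{1}{2}}.
\]
The function $s\mapsto(1-e^{-s})/s$ extends to a smooth positive function on $\mathbb{R}$. Hence $\rho_{p}$ is the product of $\psi_{p}$ and a smooth positive function. So $\rho_{p}$ is flat with respect to $U^{(p)}$, and $0<\rho_{p}<1$ on $U^{(p)}$.

Start with $A_{0}=A_{\omega_{0}}$. For $p=1,\ldots,m$, let $A_{p}$ be the section obtained by applying Proposition \ref{one step} to $A_{p-1}$, $U^{(p)}$ and $\rho_{p}$. Then $A_{m}$ is smooth and positive, $\cP A_{m}=\cP A_{0}$, and
\[
\det A_{m}=\prod_{p=1}^{m}(1-\rho_{p}^{2})\cdot\det A_{0}=e^{-h}\det A_{0}=\Big(\frac{\sigma}{\chi^{n}}\Big)^{n-1}.
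\]
Thus $A_{m}$ solves \eqref{reformulation}, and $\omega=(\sigma/\chi^{n})A_{m}^{-1}$ solves \eqref{main equation}.

The eigenvalues of $A_{m}$ with respect to $A_{0}$ are at most $2^{m}$, and their product is $e^{-h}$. So they are at least $2^{-m(n-1)}e^{-h}$. Since $\omega_{0}=(\omega_{0}^{n}/\chi^{n})A_{0}^{-1}$, we conclude that $C^{-1}\omega_{0}\leq\omega\leq C\omega_{0}$, where $C$ depends only on $m$, $n$ and an upper bound for $h$.
\end{proof}

\section{Proofs of Theorems \ref{Gauduchon conjecture} and \ref{weak closure}}\label{applications}

\subsection{The Gauduchon conjecture}

\begin{proof}[Proof of Theorem \ref{Gauduchon conjecture}]
By Gauduchon's theorem \cite{Gauduchon77}, there is a Gauduchon metric $\omega_{0}$ conformal to $\chi$. After multiplying it by a large constant, we have $\omega_{0}^{n}>\sigma$. Theorem \ref{main theorem} with $V=\{0\}$ gives a metric $\omega$ with $\omega^{n}=\sigma$ and $\de\dbar\omega^{n-1}=0$.

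For the second statement, take $\sigma=e^{F}\chi^{n}$ and use the transgression formula (see \cite{TWY08,CTW19})
\[
\mathrm{Ric}(\omega)=\mathrm{Ric}(\chi)-\frac{1}{2}dJd\log\frac{\omega^{n}}{\chi^{n}},
\]
which holds for any two almost Hermitian metrics on $(M,J)$.
\end{proof}

\subsection{Weak limits of solutions}

\begin{proof}[Proof of Theorem \ref{weak closure}]
Assume (1). Choose smooth real $(1,1)$-forms $\gamma_{1},\gamma_{2},\ldots$ which are dense among the continuous ones in the $C^{0}$ norm. Apply Theorem \ref{main theorem} to the metric $(1+\frac{1}{j})\omega_{0}$ and the space $V=\mathrm{Span}\{\gamma_{1},\ldots,\gamma_{j}\}$. We obtain solutions $\omega_{j}$ of \eqref{system}. They are uniformly equivalent to $\chi$, because the constant in Theorem \ref{main theorem} does not depend on $V$. For $i\leq j$,
\[
\int_{M}\gamma_{i}\wedge\omega_{j}^{n-1}=\Big(1+\frac{1}{j}\Big)^{n-1}\int_{M}\gamma_{i}\wedge\omega_{0}^{n-1}.
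\]
Density and the uniform bound now show that $\omega_{j}^{n-1}\to\omega_{0}^{n-1}$ as currents.

Assume (2). The arithmetic-geometric mean inequality for the eigenvalues of $\omega_{0}$ with respect to $\omega_{j}$ gives
\[
\omega_{0}\wedge\omega_{j}^{n-1}\geq\Big(\frac{\omega_{0}^{n}}{\sigma}\Big)^{\frac{1}{n}}\sigma.
\]
Integrate against a non-negative smooth function and let $j\to\infty$. This yields $\omega_{0}^{n}/\sigma\geq(\omega_{0}^{n}/\sigma)^{1/n}$ everywhere. Since $n\geq2$, we obtain (1).
\end{proof}

\begin{remark}
If $\omega_{0}^{n}>\sigma$ at some point, no subsequence of the metrics $\omega_{j}$ in Theorem \ref{weak closure} converges uniformly. Indeed, the limit would equal $\omega_{0}$ and would have volume form $\sigma$. So for every $\sigma$, the system \eqref{system} has infinitely many solutions, and a uniform two-sided bound on solutions does not imply a uniform modulus of continuity.
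\end{remark}

\end{document}
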